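\documentclass[11pt,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Proper actions without geometric finiteness]{Proper actions on $\mathrm{PO}(n,1)$ without geometric finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every discrete group acting properly on $\mathrm{PO}(n,1)$ by left and right multiplication admits a contracting equivariant map of $\HH^n$, and the quotient fibers over a hyperbolic orbifold. The contraction cannot always be made uniform, even for a surface group acting on $\PSL_2(\CC)$. This answers a question of Gu\'eritaud and Kassel.
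\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Properness problem}
Let $n\geq 2$, and let $G=\mathrm{PO}(n,1)$ be the isometry group of $\HH^n$. A discrete subgroup $\Gamma\subset G\times G$, with projections $j,\rho:\Gamma\to G$, acts on $G$ by
$$\gamma * g=\rho(\gamma)\,g\,j(\gamma)^{-1}.$$
When is this action \emph{proper}, that is, properly discontinuous? What does the quotient look like? For $n=2$, the quotients of the identity component $\PSL_2(\RR)$ are anti-de Sitter $3$-manifolds. For $n=3$, those of $\PSL_2(\CC)$ are holomorphic Riemannian $3$-manifolds of constant curvature.

Call $f:\HH^n\to\HH^n$ \emph{equivariant} if $f\circ j(\gamma)=\rho(\gamma)\circ f$ for all $\gamma$. Writing $\ell$ for translation length, set
$$C(j,\rho):=\inf_{f \text{ equivariant}}\Lip(f)\ \geq\ C'(j,\rho):=\sup_{\ell(j(\gamma))>0}\ \frac{\ell(\rho(\gamma))}{\ell(j(\gamma))}.$$
Salein~\cite{sal} noticed that $C(j,\rho)<1$ implies properness when $j$ is discrete and injective. A converse was obtained by Kassel~\cite{kphd} for convex cocompact $j$ and $n=2$. The most general version, due to Gu\'eritaud and Kassel, with the fibration coming from their work with Danciger, is the following.

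\begin{theoremA} \cite[Th.~1.8]{guk}, \cite[Th.~1.2]{dgk}
Suppose that $j$ is injective and geometrically finite, and that $\ell(j(\gamma))>\ell(\rho(\gamma))$ for some $\gamma$. Then $\Gamma$ acts properly on $G$ if and only if $C(j,\rho)<1$. In that case, if $\Gamma$ is torsion-free, $\Gamma\backslash G$ fibers over $j(\Gamma)\backslash\HH^n$ with fiber $\mathrm{O}(n)$.
\end{theoremA}

This theorem is the source of the extension problem for contractions studied in~\cite{gue}, and of Tholozan's geometric fibration conjecture (see~\cite[\S1.6]{kmt}). Later properness criteria~\cite{ggkw,kt} cover other homogeneous spaces, but they concern cocompact actions or quasi-isometrically embedded groups.

Beyond geometric finiteness, little was known. The criterion $C(j,\rho)<1$ fails for some infinitely generated groups~\cite[\S10.1]{guk}. Gu\'eritaud and Kassel asked whether it holds for finitely generated, geometrically infinite ones~\cite[\S1.4 and App.~C]{guk}. To our knowledge, the quotients had not been described in either case.

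\subsubsection*{Main results}
Our first theorem has no finiteness hypothesis, and allows torsion.

\begin{theorem}\label{main}
For any discrete subgroup $\Gamma\subset G\times G$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma$ acts properly on $G$.
\item[(ii)] Up to exchanging $j$ and $\rho$, the representation $j$ is discrete with finite kernel, and there is a smooth equivariant map $f:\HH^n\to\HH^n$ such that $\Vert \mathrm{d}f_x\Vert<1$ for all $x$ and, for $p\in\HH^n$ fixed,
\begin{equation}\label{diverge}
d(p,x)-d(f(p),f(x))\longrightarrow+\infty \quad\text{as } x\to\infty \text{ in } \HH^n.
\end{equation}
\end{enumerate}
In that case the sets $\{g\in G,\ g(x)=f(x)\}$, for $x\in\HH^n$, are the fibers of a smooth $\Gamma$-equivariant fiber bundle $G\to\HH^n$.
\end{theorem}

These fibers are translates of the maximal compact subgroup $\mathrm{O}(n)$. So the geometric conclusion of Theorem~A holds for all proper actions.

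\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] Every quotient of $G$ by a torsion-free group acting properly is a smooth bundle over a complete hyperbolic $n$-manifold, with fiber $\mathrm{O}(n)$.
\item[(b)] Every quotient of $\PSL_2(\RR)$ by a subgroup of $\PSL_2(\RR)^2$ acting freely and properly is Seifert fibered by timelike geodesics.
\item[(c)] Every quotient of $\PSL_2(\CC)$ by a finitely generated torsion-free subgroup of $\PSL_2(\CC)^2$ acting properly is \emph{tame}: it is diffeomorphic to the interior of a compact manifold with boundary.
\end{enumerate}
\end{corollary}

The uniformity in Theorem~A, on the other hand, does not survive. The question of Gu\'eritaud and Kassel has a negative answer already for $n=3$, the first dimension in which it arises.

\begin{theorem}\label{example}
There exist a closed surface group $\Gamma$, a discrete injective representation $j:\Gamma\to\PSL_2(\CC)$, an analytic family of representations $(\rho_\theta:\Gamma\to\PSL_2(\CC))_{\theta\in\RR}$ and a countable dense set $\Theta\subset\RR$ such that:
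\begin{itemize}
\item $C(j,\rho_\theta)=C'(j,\rho_\theta)=1$ for every $\theta$;
\item $(j,\rho_\theta)(\Gamma)$ acts properly if and only if $\theta\notin\Theta$.
\end{itemize}
\end{theorem}

In particular these proper actions are not sharp in the sense of~\cite{kk}.

\subsection*{About the method}
The proof of Theorem~A finds a maximally stretched lamination when $C(j,\rho)\geq 1$, and uses its recurrence to contradict properness. Theorem~\ref{example} shows that this cannot work in general. We build $f$ directly, in three steps.

First, each point is sent to its optimal image relative to a single orbit, a construction of Lang and Schroeder~\cite{las}. Gu\'eritaud~\cite[\S2.3]{gue} observed that in negative curvature such independent choices obey the Lipschitz bound up to an additive error $\log 2$. We adapt his estimate, and show that properness forces the resulting map $h$ to satisfy~\eqref{diverge}.

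Second, the error is removed. We place the source of $h$ on a dilated copy of the hyperboloid, where the error disappears, much as one adds a coordinate before applying Kirszbraun's theorem in Euclidean space. We then extend to the true hyperboloid one orbit at a time, using the inequality behind Valentine's theorem~\cite{val}. In the equality case, a maximum principle on $\Gamma$ takes the place of recurrence. This gives $1$-Lipschitz maps close to $h$ that are \emph{constant} near any prescribed point.

Third, we average countably many such maps, a device used in~\cite{guk}. The uniform extension theorem and the conjectures of~\cite{gue} are neither used nor addressed here.

For Theorem~\ref{example}, $j(\Gamma)$ is the fiber group of a closed hyperbolic $3$-manifold and $\rho_\theta$ is a real cohomology class of the fiber. The monodromy turns this class by an irrational angle, so its maximal stretch is approached without being attained. We concentrate the stretch on short geodesics by Dehn filling; the same effect on cohomology classes appears in~\cite{bd}.

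\subsubsection*{Plan}
Section~\ref{prelim} recalls two known tools. Section~\ref{secmain} proves Theorem~\ref{main} and Corollary~\ref{cor}, and Section~\ref{secex} proves Theorem~\ref{example}. Section~\ref{seconc} lists some questions.

\subsection*{Notation}
We use two copies $X,Y$ of $\HH^n$, and write $\gamma x:=j(\gamma)x$ on $X$ and $\gamma y:=\rho(\gamma)y$ on $Y$. The open ball of center $x$ and radius $r$ is $\BB_x(r)$. We write $\gamma\to\infty$ when $\gamma$ leaves every finite subset of $\Gamma$.

\noindent We realize $\HH^n$ as the upper unit hyperboloid of the form $a\cdot b=a_0b_0-a_1b_1-\dots-a_nb_n$, so that $x\cdot x'=\cosh d(x,x')$. The group $G$ acts linearly and preserves the convex cone $\FF:=\RR_{>0}\,\HH^n$. For $w\in\FF$ and $x,x'\in\HH^n$ we have
\begin{align}
w\cdot w&\leq (w\cdot x)^2, \quad\text{with equality only if } w\in\RR x, \label{cs}\\
w\cdot x'&\leq \mathrm{e}^{d(x,x')}\; w\cdot x. \label{harnack}
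\end{align}

\section{Properness and balanced points}\label{prelim}

Fix $p\in X$ and $q\in Y$, and let
$$\delta(\gamma):=d(p,\gamma p)-d(q,\gamma q).$$
Another choice of $p,q$ changes $\delta$ by a bounded amount. The next lemma combines the criterion of Benoist and Kobayashi~\cite{ben,kob} with a theorem of Kassel~\cite{kas}. We include the short proof, since we allow torsion.

\begin{lemma}\label{criterion}
The group $\Gamma$ acts properly on $G$ if and only if, up to exchanging $j$ and $\rho$, one has $\delta(\gamma)\to+\infty$ as $\gamma\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is infinite and that $p,q$ are the same point of $\HH^n$, with stabilizer $K$. Put $|g|:=d(p,gp)$. The triangle inequality gives $|\gamma*g|\geq|\delta(\gamma)|-|g|$. Conversely, write $j(\gamma)=ka_sk'$ and $\rho(\gamma)=la_tl'$, where $k,k',l,l'\in K$, $s,t\geq0$, and $(a_s)$ is the group of translations along a line through $p$. Then $g:=l'^{-1}k'\in K$ satisfies $|\gamma*g|=|s-t|=|\delta(\gamma)|$. So properness is equivalent to $|\delta(\gamma)|\to\infty$.

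Assume this holds. By Schur's theorem a torsion subgroup of a complex linear group is relatively compact, so $\Gamma$ has an element $\sigma$ of infinite order. The function $\delta$ is invariant under inversion, and multiplication by a fixed element on either side changes it by a bounded amount. Hence there is a finite set $\Phi\subset\Gamma$ outside which $\delta(\gamma)$ is nonzero and has the same sign as $\delta(\gamma\sigma^{\pm1})$. Up to exchanging $j$ and $\rho$, it follows that $\delta(\sigma^k)\to+\infty$ as $|k|\to\infty$. Then $\delta(\gamma\sigma^k)\to+\infty$ for each $\gamma$. Thus $\delta$ is positive on every coset $\gamma\langle\sigma\rangle$ that misses $\Phi$, and at all but finitely many points of the finitely many other cosets.
\end{proof}

The second tool is the first-order condition used in~\cite{las,gue}, written in the hyperboloid model.

\begin{lemma}\label{balance}
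Let $(\phi_i)$ be a compact family, in the $C^1$ topology, of functions near $y\in Y$, and suppose that $\max_i\phi_i$ has a local minimum at $y$. Call $i$ \emph{active} if $\phi_i(y)$ equals this minimum. Suppose that for each active $i$ the differential of $\phi_i$ at $y$ is $v\mapsto b_i\cdot v$, with $b_i\in\FF$. Then $y$ is a finite positive linear combination of vectors $b_i$ with $i$ active.
\end{lemma}

\begin{proof}
The active differentials form a compact set. If $0$ were outside its convex hull, they would all be negative on some tangent vector, and $\max_i\phi_i$ would decrease in that direction. So a finite convex combination of active $b_i$ is orthogonal to $\mathrm{T}_yY=y^\perp$. Being in $\FF$, it is a positive multiple of $y$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

The implication (ii)$\Rightarrow$(i) follows from Lemma~\ref{criterion}, taking $q=f(p)$ and $x=\gamma p$ in~\eqref{diverge}. From now on we assume (i), hence that $\delta(\gamma)\to+\infty$. In particular $\Gamma$ acts properly on $X$, which means that $j$ is discrete with finite kernel. Moreover
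\begin{equation}\label{decay}
\frac{y\cdot\gamma y'}{x\cdot\gamma x'}\longrightarrow0\quad\text{as }\gamma\to\infty,
\end{equation}
uniformly for $x,x'\in X$ and $y,y'\in Y$ in bounded sets.

\subsection{Optimal images}
For $x\in X$, define a function on $Y$ by
$$\varphi_x(y):=\sup_{\gamma\in\Gamma}\ \frac{y\cdot\gamma q}{x\cdot\gamma p}.$$
By~\eqref{decay}, this is locally a maximum of finitely many strictly convex functions. It is also proper, so it attains its minimum $\Lambda_x>0$ at a unique point $h(x)$. Uniqueness makes $h:X\to Y$ equivariant.

\begin{lemma}\label{optimal}
The map $h$ satisfies:
\begin{enumerate}
\item[(a)] $h(x)\cdot h(x')\leq 2\,x\cdot x'$ for all $x,x'\in X$;
\item[(b)] $(h(x)\cdot q)/(x\cdot p)\to0$ as $x\to\infty$ in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{balance} we can write $h(x)=\sum\lambda_i\,\gamma_iq$, with $\lambda_i>0$ and $h(x)\cdot\gamma_iq=\Lambda_x\,x\cdot\gamma_ip$. Let $w:=\sum\lambda_i\,\gamma_ip$. From $h(x)\cdot h(x)=1$ we get
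\begin{equation}\label{wx}
w\cdot x=1/\Lambda_x.
\end{equation}

(a) By symmetry, assume $\Lambda_{x'}\leq\Lambda_x$. Then
\begin{align*}
h(x)\cdot h(x')=\sum\lambda_i\,\gamma_iq\cdot h(x')&\leq\Lambda_{x'}\;w\cdot x' &&\text{(definition of $\Lambda_{x'}$)}\\
&\leq \mathrm{e}^{d(x,x')}\,\Lambda_{x'}/\Lambda_x &&\text{by \eqref{harnack} and \eqref{wx}}\\
&\leq 2\cosh d(x,x').
\end{align*}
In particular $h$ is bounded on bounded sets.

(b) Fix $\varepsilon>0$. By~\eqref{decay} there is $A>0$ such that $q\cdot\gamma q\leq\varepsilon\,p\cdot\gamma p+A$ for all $\gamma$. Let $R:=d(x,\Gamma p)$, so that $\sum\lambda_i\leq (w\cdot x)/\cosh R$. Using~\eqref{cs} and~\eqref{wx},
$$1=\sum_{i,k}\lambda_i\lambda_k\;\gamma_iq\cdot\gamma_kq\ \leq\ \varepsilon\,w\cdot w+A\Big(\sum\lambda_i\Big)^2\ \leq\ \frac{1}{\Lambda_x^2}\Big(\varepsilon+\frac{A}{\cosh^2R}\Big).$$
Hence $\Lambda_x\to0$ as $R\to\infty$. Since $h(x)\cdot q\leq\Lambda_x\,x\cdot p$, this proves (b) along sequences with $R\to\infty$. If instead $x\to\infty$ with $R$ bounded, then $x=\gamma x_0$ with $x_0$ bounded and $\gamma\to\infty$. As $h(x)=\gamma h(x_0)$ with $h(x_0)$ bounded, (b) follows from~\eqref{decay}.
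\end{proof}

\subsection{One-orbit extension}
Let $2X:=\{2x,\ x\in X\}\subset\FF$. A \emph{pair} is an element $(a,b)$ of $(X\cup2X)\times Y$. We call it \emph{tight} if $a\in X$. The group $\Gamma$ acts on pairs diagonally. Two pairs $(a,b)$ and $(a',b')$ are \emph{compatible} if
$$b\cdot b'\leq a\cdot a'.$$
For tight pairs this is the $1$-Lipschitz condition $d(b,b')\leq d(a,a')$.

Let $Z_0$ be the closure of $\{(2x,h(x)),\ x\in X\}$. It contains no tight pair, and its elements are mutually compatible by Lemma~\ref{optimal}(a). A set $Z$ is \emph{admissible} if it is a closed $\Gamma$-invariant set of mutually compatible pairs containing $Z_0$. Compatibility with $(2x,h(x))$ shows that
\begin{equation}\label{near}
b\cdot h(x)\leq4\quad\text{whenever }(a,b)\in Z\text{ and }a\in\{x,2x\}.
\end{equation}

\begin{lemma}\label{orbit}
Let $Z$ be admissible, and let $x\in X$ have stabilizer $\Gamma_x$. There exist $\Lambda\leq1$ and a point $y\in Y$ fixed by $\Gamma_x$ such that
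\begin{equation}\label{bounds}
\begin{array}{rcll}
b\cdot y&\leq&\Lambda\;a\cdot x&\text{ for all }(a,b)\in Z,\\[2pt]
y\cdot\gamma y&\leq&\Lambda\;x\cdot\gamma x&\text{ for all }\gamma\in\Gamma\smallsetminus\Gamma_x.
\end{array}
\end{equation}
In particular $Z\cup\Gamma(x,y)$ is admissible. If $Z=Z_0$, one can take $\Lambda<1$.
\end{lemma}

\begin{proof}
For $y\in Y$, let $\psi(y)$ be the least $\Lambda$ satisfying~\eqref{bounds}. It is the supremum of the functions
$$y\mapsto\frac{b\cdot y}{a\cdot x}\quad\big((a,b)\in Z\big)\qquad\text{and}\qquad y\mapsto\frac{y\cdot\gamma y}{x\cdot\gamma x}\quad(\gamma\notin\Gamma_x).$$
Locally uniformly in $y$, the former tend to $0$ as $a\to\infty$, by~\eqref{near} and Lemma~\ref{optimal}(b). The latter tend to $0$ as $\gamma\to\infty$, by~\eqref{decay}. So $\psi$ is locally the maximum of a compact family of smooth convex functions. It is also proper and $\Gamma_x$-invariant. Its minimum set is therefore compact, convex and $\Gamma_x$-invariant, and contains a point $y$ fixed by $\Gamma_x$. Let $\Lambda:=\psi(y)$.

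If $\Lambda<1$ there is nothing to prove, so suppose $\Lambda\geq1$. Since $Z$ is invariant and $\Gamma_x$ fixes $y$, we then have
\begin{equation}\label{allpairs}
b\cdot b'\leq\Lambda\;a\cdot a'\quad\text{for all }(a,b),(a',b')\in Z\cup\Gamma(x,y).
\end{equation}
The differential of $y\mapsto y\cdot\gamma y$ is $v\mapsto(\gamma y+\gamma^{-1}y)\cdot v$, and $\gamma$ is active if and only if $\gamma^{-1}$ is. Lemma~\ref{balance} thus provides finitely many $\lambda_i>0$, and pairs $(a_i,b_i)$ in $Z$ or in $(\Gamma\smallsetminus\Gamma_x)(x,y)$, with
$$y=\sum\lambda_ib_i\qquad\text{and}\qquad b_i\cdot y=\Lambda\;a_i\cdot x.$$
The vector $w:=\sum\lambda_ia_i$ satisfies $w\cdot x=1/\Lambda$. By~\eqref{allpairs} and~\eqref{cs},
\begin{equation}\label{gram}
1=\sum_{i,k}\lambda_i\lambda_k\;b_i\cdot b_k\ \leq\ \Lambda\;w\cdot w\ \leq\ \Lambda\,(w\cdot x)^2=1/\Lambda.
\end{equation}
Hence $\Lambda=1$, which proves the first statement.

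It remains to reach a contradiction when $Z=Z_0$. Equality holds throughout~\eqref{gram}. So $w=x$, and $a_i\cdot a_i=b_i\cdot b_i=1$ for every $i$. Thus all the $(a_i,b_i)$ are tight, and none lies in $Z_0$. We obtain elements $\gamma_i\notin\Gamma_x$ with
\begin{equation}\label{both}
x=\sum\lambda_i\,\gamma_ix\qquad\text{and}\qquad y=\sum\lambda_i\,\gamma_iy.
\end{equation}
Consider the function $D(\gamma):=x\cdot\gamma x-y\cdot\gamma y$ on $\Gamma$. It is nonnegative by~\eqref{allpairs}, vanishes at the identity, and has finitely many zeros by~\eqref{decay}. By~\eqref{both},
$$D(\gamma)=\sum\lambda_i\,D(\gamma\gamma_i),$$
so the zero set of $D$ is stable under right multiplication by each $\gamma_i$. The $\gamma_i$ therefore generate a finite group, which fixes a point $o\in X$. Taking the product of the first identity in~\eqref{both} with $o$ gives $\sum\lambda_i=1$. Taking its product with $x$ gives $1=\sum\lambda_i\,x\cdot\gamma_ix>\sum\lambda_i$, because $\gamma_ix\neq x$. This is a contradiction.
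\end{proof}

\subsection{Averaging maps}

\begin{lemma}\label{constant}
For each $x\in X$ there is an equivariant $1$-Lipschitz map $f_x:X\to Y$ which is constant near $x$ and satisfies $f_x\cdot h\leq4$ on $X$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{orbit} to $Z_0$ and $x$, obtaining $y$ and $\Lambda<1$. Choose $\varepsilon>0$ with $\mathrm{e}^{2\varepsilon}\Lambda\leq1$. We claim that the closed invariant set
$$Z_0\ \cup\ \Gamma\big(\overline{\BB_x(\varepsilon)}\times\{y\}\big)$$
is admissible. Let $x',x''\in\overline{\BB_x(\varepsilon)}$. By~\eqref{bounds} and~\eqref{harnack}, we have $b\cdot y\leq a\cdot x'$ for $(a,b)\in Z_0$, and $y\cdot\gamma y\leq x'\cdot\gamma x''$ for $\gamma\notin\Gamma_x$. The last inequality also holds for $\gamma\in\Gamma_x$, since then $y\cdot\gamma y=1$. This proves the claim.

Now use Lemma~\ref{orbit} to add, one after the other, orbits of tight pairs over the points of a dense sequence of $X$. The closure of the union is admissible. By~\eqref{near} and the local boundedness of $h$, it contains a tight pair over every point of $X$. Its tight pairs form the graph of the required map.
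\end{proof}

Choose points $(x_k)_{k\geq1}$, and open balls $B_k$ covering $X$, such that $f_{x_k}$ is constant on $B_k$. Let $F(x)$ be the barycenter of the points $f_{x_k}(x)$ with weights $2^{-k}$. Barycenters in $Y$ commute with isometries, lie in the closed convex hull of the given points, and are $1$-Lipschitz for the Wasserstein distance $W_1$~\cite[\S6]{stu}. Hence $F$ is equivariant, stays at bounded distance from $h$, and satisfies
$$d(F(x),F(x'))\leq\sum_k2^{-k}\,d\big(f_{x_k}(x),f_{x_k}(x')\big).$$
So $F$ is $1$-Lipschitz on $X$, and $(1-2^{-k})$-Lipschitz on $B_k$.

We smooth $F$ by a convolution of variable radius, in the manner of~\cite{gw}. Let $\kappa$ be a smooth radial probability density supported in the unit ball of $\RR^n$. Given a smooth invariant function $r:X\to(0,1)$, set
$$I(x):=\int_{\mathrm{T}_xX}F\big(\exp_x(r(x)v)\big)\,\kappa(v)\,\mathrm{d}v\ \in\FF,\qquad f:=\frac{I}{\sqrt{I\cdot I}}.$$
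The map $f$ is equivariant, and it is smooth, as one sees by taking $\exp_x(r(x)v)$ as the variable of integration. Balls being convex, $d(f(x),F(x))\leq r(x)$.

If $x$ moves at unit speed and $v$ is a parallel vector of norm $\leq1$, the point $\exp_x(r(x)v)$ moves at speed at most $\cosh r(x)+\Vert\mathrm{d}r_x\Vert$. Give $\RR^{n+1}$ the Euclidean norm obtained from the Lorentzian form by making $F(x)$ and $F(x)^\perp$ both positive. The inclusion of $\BB_{F(x)}(2r(x))$ into $\RR^{n+1}$, and the radial projection from its linear convex hull back to $Y$, are then $(1+O(r(x)))$-Lipschitz. Therefore
\begin{equation}\label{smooth}
\Vert\mathrm{d}f_x\Vert\leq\big(1+O(r(x))\big)\big(\cosh r(x)+\Vert\mathrm{d}r_x\Vert\big)\;\Lip\big(F|_{\BB_x(2r(x))}\big),
\end{equation}
with a universal implied constant.

For each compact $Q\subset X$ there is $\varepsilon_Q>0$ such that $F$ is $(1-\varepsilon_Q)$-Lipschitz on all balls of radius $\varepsilon_Q$ centered in $\Gamma Q$. Take a locally finite smooth invariant partition of unity $(\beta_k)$, with supports compact modulo $\Gamma$, and let $r:=\sum\varepsilon_k\beta_k$. Each support meets only finitely many others. So for sufficiently small $\varepsilon_k>0$, inequality~\eqref{smooth} gives $\Vert\mathrm{d}f_x\Vert<1$ everywhere.

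Finally, $f$ is at bounded distance from $h$, so Lemma~\ref{optimal}(b) yields~\eqref{diverge}. This proves (i)$\Rightarrow$(ii).

\subsection{Fibration of the whole group}
We now argue as in~\cite{dgk}, with~\eqref{diverge} replacing uniform contraction. Let $f$ be as in (ii), let $g\in G$, and put $T:=g^{-1}\circ f$. With $c:=d(p,Tp)$ we have $d(p,Tx)\leq d(p,x)+c$ for all $x$. By~\eqref{diverge} there is $R$ such that $d(p,Tx)\leq d(p,x)$ whenever $d(p,x)\geq R$. So $T$ maps $\overline{\BB_p(R+c)}$ into itself, and has a fixed point by Brouwer's theorem. This fixed point is unique, because $T$ strictly decreases distances.

The manifold
$$P:=\{(x,g)\in X\times G,\ g(x)=f(x)\}$$
is a smooth bundle over $X$ with fiber $\mathrm{O}(n)$, and $\Gamma$ acts on it by $\gamma(x,g)=(\gamma x,\gamma*g)$. We have just shown that the equivariant projection $P\to G$ is bijective. Its inverse is smooth by the implicit function theorem, since $\mathrm{Id}-\mathrm{d}T$ is invertible at the fixed point of $T$. Theorem~\ref{main} is proved. \qed

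\begin{proof}[Proof of Corollary~\ref{cor}]
If $\Gamma$ is torsion-free, it acts freely on $X$, and the bundle descends to a bundle over $M:=j(\Gamma)\backslash\HH^n$. This is (a).

For $n=2$, the fibers in $\PSL_2(\RR)$ are translates of $\mathrm{SO}(2)$, hence closed timelike geodesics. The stabilizer of each is a finite group, acting freely on it by rotations. This gives (b).

In case (c), the tameness theorem of Agol~\cite{agol} and Calegari--Gabai~\cite{cg} says that $M$ is the interior of a compact manifold $\overline M$. Over an open collar $\partial\overline M\times[0,1)$, our $\mathrm{SO}(3)$-bundle is pulled back from $\partial\overline M$. So it extends to $\overline M$.
\end{proof}

\section{Proof of Theorem~\ref{example}}\label{secex}

\subsection{A link in a mapping torus}
Let $S$ be a closed oriented surface of genus~$3$. The matrix
$$\begin{pmatrix}A&-\mathrm{Id}\\ \mathrm{Id}&0\end{pmatrix}\in\mathrm{Sp}(4,\ZZ),\qquad A=\begin{pmatrix}0&1\\1&2\end{pmatrix},$$
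has an eigenvalue $\omega=\mathrm{e}^{\mathrm{i}\alpha}$ with $\omega+\omega^{-1}=1-\sqrt2$. The Galois conjugate $1+\sqrt2$ exceeds~$2$, so $\omega$ is not a root of unity and $\alpha/\pi$ is irrational. Since the mapping class group surjects onto $\mathrm{Sp}(6,\ZZ)$, there are a mapping class $\phi_0$ and a nonzero $\zeta\in H^1(S;\CC)$ with $\phi_0^*\zeta=\omega\zeta$.

Choose an oriented simple closed curve $c$ with $\zeta(c)\neq0$, and scale $\zeta$ so that $\zeta(c)=1$. Let $c'$ be a simple closed curve disjoint from $c$, homologous but not isotopic to it. The complement $\Sigma$ of an open regular neighborhood of $c\cup c'$ has two components, each of genus one.

There is a pseudo-Anosov class $\tau$ acting trivially on homology~\cite{th88}, and its orbits in the curve complex go to infinity~\cite{mm}. For $k$ large, $\phi:=\tau^k\phi_0$ therefore has the property that no essential curve is disjoint from both $c$ and $\phi(c)$. We still have $\phi^*\zeta=\omega\zeta$.

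Let $N$ be the mapping torus of $\phi$. View $c\cup c'$ as a link in one fiber, and let $N_0$ be its exterior.

\begin{lemma}
The interior of $N_0$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\begin{proof}
Cutting $N_0$ along $\Sigma$ gives $S\times[0,1]$, in which the two copies of $\Sigma$ are $\Sigma\times\{1\}$ and $\phi(\Sigma)\times\{0\}$. Both are incompressible. So $N_0$ is irreducible and $\pi_1N_0$ contains $\pi_1S$. In particular $N_0$, which has nonempty boundary, is not Seifert fibered. By Thurston's hyperbolization theorem for Haken manifolds~\cite{th82}, it suffices to show that each incompressible torus $T$ is boundary-parallel.

Put $T$ in minimal position with respect to $\Sigma$. As $S\times[0,1]$ contains no incompressible torus, $\Sigma$ cuts $T$ into incompressible annuli. None joins $S\times\{0\}$ to $S\times\{1\}$, since this would give an essential curve disjoint from $c$ and $\phi(c)$. So each is parallel to an annulus in $S\times\{0,1\}$~\cite{wal}. By minimality the latter is not contained in a copy of $\Sigma$, so it surrounds a copy of $c$ or of $c'$. Since $c$ and $c'$ are not isotopic, all the annuli of $T$ go around the same component of the link. Thus $T$ is homotopic into $\partial N_0$, hence boundary-parallel~\cite{wal}.
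\end{proof}

Let $\widetilde N\cong S\times\RR$ be the infinite cyclic cover of $N$, and $\widetilde N_0$ the preimage of $N_0$. Let $t$ be the generating deck transformation for which $t^*\zeta=\omega\zeta$. Call a closed complex $1$-form $\eta$ on such a cover \emph{twisted} if $t^*\eta=\omega\eta$. Its pointwise norm $|\eta|$ is then $t$-invariant, for any metric lifted from the base.

Fix a lift to $\widetilde N$ of the fiber containing the link. On the two corresponding boundary tori of $\widetilde N_0$, let $\mu,\mu'$ be the meridians, and let $\nu,\nu'$ be the longitudes parallel to $c,c'$ in the fiber. We need two twisted forms.

\noindent$\bullet$ The class $\zeta$ has a twisted representative $\eta^0$ on $\widetilde N$. Indeed, any representative $\eta'$ satisfies $t^*\eta'-\omega\eta'=\mathrm{d}u$ for some function $u$. The equation $t^*v-\omega v=-u$ can be solved one fundamental domain at a time, and we take $\eta^0:=\eta'+\mathrm{d}v$. Its periods are $1$ on $\nu,\nu'$ and $0$ on $\mu,\mu'$.

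\noindent$\bullet$ Let $\Sigma_1$ be one component of $\Sigma$, in the chosen lift of the fiber. Take a closed form dual to $\Sigma_1$ and supported near it, and extend it to a twisted form $\eta^1$ on $\widetilde N_0$. Its periods are $0$ on $\nu,\nu'$. Each of $\mu,\mu'$ crosses $\Sigma_1$ once, and we orient them so that both periods are $-1$.

For $m\in\mathbb N$, the twisted form $\eta^0+m\eta^1$ thus has period $1$ on $\nu$ and $\nu'$, and period $0$ on the slopes $\mu+m\nu$ and $\mu'+m\nu'$.

\subsection{Concentrating the class on short geodesics}
For $m\geq1$, let $N_m$ be the Dehn filling of $N_0$ along these two slopes. Such a surgery composes the monodromy with powers of the Dehn twists about $c$ and $c'$. So $N_m$ still fibers with fiber $S$, and its infinite cyclic cover $\widetilde N_m\supset\widetilde N_0$ has fundamental group $\Gamma:=\pi_1S$.

Thurston's Dehn surgery theorem (\cite[\S5.8]{thnotes}, \cite[Ch.~E]{bp}) gives the following for all large $m$.
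\begin{itemize}
\item The manifold $N_m$ is hyperbolic, and the cores of the filling tori are closed geodesics $c_m,c'_m$.
\item These geodesics have disjoint embedded tubular neighborhoods $V,V'$, whose radii $R,R'$ tend to infinity with $m$.
\item The complement of the interiors of $V,V'$ is identified with $N_0$, carrying a fixed metric, by a map whose bi-Lipschitz constant is bounded independently of $m$.
\end{itemize}
Below, implied constants do not depend on $m$. We use the same names for the lifts of $c_m,c_m',V,V'$ corresponding to the chosen fiber, and write $\ell,\ell'$ for the lengths of $c_m,c'_m$. By symmetry we assume $\ell\leq\ell'$. Let $U_k\subset\widetilde N_m$ be the union of the closed tubes of radius $2$ around $t^kc_m$ and $t^kc'_m$.

\begin{lemma}\label{form}
For $m$ large there is a piecewise smooth twisted form $\eta$ on $\widetilde N_m$, with Lipschitz local primitives, such that:
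\begin{enumerate}
\item[(a)] $|\eta|\leq1/2$ outside $\bigcup_{k\in\ZZ}U_k$;
\item[(b)] on $U_k$, the form $\eta$ is $\omega^k$ times a real form of norm at most $1$;
\item[(c)] the period of $\eta$ on $t^kc_m$ is $\omega^k\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cylindrical coordinates, the metric of $V$ is
$$\mathrm{d}r^2+\sinh^2r\,\mathrm{d}\vartheta^2+\cosh^2r\,\mathrm{d}z^2.$$
The closed form $\mathrm{d}z/\ell$ has norm $1/(\ell\cosh r)$. Orient the core so that it is homotopic to $\nu$ in $V$. Then $\mathrm{d}z/\ell$ has the same periods on $\partial V$ as $\eta^0+m\eta^1$, namely $1$ on $\nu$ and $-m$ on $\mu$.

The flat torus $\partial V$ is uniformly bi-Lipschitz to a fixed marked torus, and the restriction of $\mathrm{d}z/\ell$ to it is parallel. Its norm is therefore comparable to its largest period on $\mu,\nu$:
\begin{equation}\label{size}
\frac{1}{\ell\cosh R}\asymp m.
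\end{equation}
In particular $m\ell\to0$ as $m\to\infty$.

We have $|\eta^0+m\eta^1|=O(m)$ on $\widetilde N_0$. On $\partial V$ we can thus write $\eta^0+m\eta^1-\mathrm{d}z/\ell=\mathrm{d}u$, with $|\mathrm{d}u|=O(m)$. As $\partial V$ has bounded diameter, we can also take $|u|=O(m)$. Extend $u$ to $V$ as a function that is linear on each radial segment of the collar $\{R-1\leq r\leq R\}$ and vanishes for $r\leq R-1$. Then $|\mathrm{d}u|=O(m)$ on $V$. The form $\mathrm{d}z/\ell+\mathrm{d}u$ on $V$ has the same restriction to $\partial V$ as $\eta^0+m\eta^1$, so their local primitives can be glued continuously. By~\eqref{size}, it has norm $O(m)$ on the collar.

Do the same in $V'$, extend to the other tubes by the rule $t^*\eta=\omega\eta$, and multiply the resulting form by $\ell$. We get a twisted form $\eta$ which equals $\mathrm{d}z$ on $\{r\leq R-1\}\subset V$ and $(\ell/\ell')\,\mathrm{d}z$ on $\{r\leq R'-1\}\subset V'$. Outside the translates of these two regions, its norm is $O(m\ell)$, hence at most $1/2$ for large $m$. Since $|\mathrm{d}z|=1/\cosh r$ and $\cosh2>2$, all three properties follow.
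\end{proof}

\subsection{The representations}
Fix $m$ as in Lemma~\ref{form}, and let $j:\Gamma\to\PSL_2(\CC)$ be the holonomy of $\widetilde N_m$. For $\theta\in\RR$, set $\eta_\theta:=\mathrm{Re}(\mathrm{e}^{\mathrm{i}\theta}\eta)$. Fix an oriented geodesic of $\HH^3$ through $q$, and let $\rho_\theta(\gamma)$ be the translation along it by the period $\int_\gamma\eta_\theta$. By Lemma~\ref{form},
\begin{equation}\label{norms}
|\eta_\theta|\leq|\cos(\theta+k\alpha)|\ \text{ on }U_k,\qquad|\eta_\theta|\leq1/2\ \text{ outside }\textstyle\bigcup_kU_k.
\end{equation}

A primitive of $\eta_\theta$ on $\HH^3$ is an equivariant $1$-Lipschitz map to the chosen geodesic, so $C(j,\rho_\theta)\leq1$. If $\gamma_k\in\Gamma$ represents $t^kc_m$, then
\begin{equation}\label{ratio}
\frac{\ell(\rho_\theta(\gamma_k))}{\ell(j(\gamma_k))}=|\cos(\theta+k\alpha)|.
\end{equation}
As $\alpha/\pi$ is irrational, the supremum over $k$ is $1$. Hence $C(j,\rho_\theta)=C'(j,\rho_\theta)=1$.

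Let $\Theta:=\pi\ZZ+\alpha\ZZ$. If $\theta\in\Theta$, the ratio~\eqref{ratio} equals $1$ for some $k$. Then $\delta$ is bounded on the powers of $\gamma_k$, and the action is not proper by Lemma~\ref{criterion}.

Suppose $\theta\notin\Theta$. Fix $B>0$ and consider $\gamma\in\Gamma$ with $\delta(\gamma)\leq B$. Let $\sigma$ be the geodesic loop of $\widetilde N_m$ obtained by projecting $[p,\gamma p]$. Then
\begin{equation}\label{defect}
\int_\sigma\big(1-|\eta_\theta|\big)\,\mathrm{d}s\ \leq\ \mathrm{length}(\sigma)-\Big|\int_\sigma\eta_\theta\Big|\ =\ \delta(\gamma)\ \leq\ B.
\end{equation}
By~\eqref{norms}, the part of $\sigma$ outside $\bigcup_kU_k$ has length at most $2B$. The tubes making up this union have bounded diameters, and their mutual distances are bounded below. So $\sigma$ passes from one tube to another a bounded number of times, and stays in a compact set depending only on $B$.

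This compact set meets finitely many $U_k$. For each of them $|\cos(\theta+k\alpha)|<1$, because $\theta\notin\Theta$. Hence $|\eta_\theta|\leq1-\varepsilon$ along $\sigma$, for some $\varepsilon>0$ independent of $\gamma$. By~\eqref{defect}, $d(p,\gamma p)\leq B/\varepsilon$, which leaves finitely many possibilities for $\gamma$. Thus $\delta(\gamma)\to+\infty$, and the action is proper by Lemma~\ref{criterion}. \qed

\section{Conclusion}\label{seconc}

When $j(\Gamma)$ is cocompact, the function $\Vert\mathrm{d}f\Vert$ of Theorem~\ref{main} attains its maximum, so we recover that case of Theorem~A without using laminations. Corollary~\ref{cor}(c) has no analogue for $n\geq4$, even with $\rho$ trivial: there are then finitely generated discrete subgroups of $G$ that are not finitely presented~\cite{kp}.

The representations $\rho_\theta$ of Theorem~\ref{example} have abelian image, and the proof relies on this to rotate them.

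\begin{question}
Is there a finitely generated, Zariski-dense subgroup of $\PSL_2(\CC)^2$ acting properly on $\PSL_2(\CC)$, with $j$ discrete and $C(j,\rho)=1$?
\end{question}

Theorem~A has an infinitesimal version~\cite{dgk}, in which contracting vector fields fiber Margulis spacetimes with convex cocompact linear part. Our argument does not carry over directly, because the factor $2$ in Lemma~\ref{optimal}(a) does not tend to $1$ as $\rho$ approaches $j$.

\begin{question}
Which Margulis spacetimes with infinitely generated fundamental group are fibered by timelike geodesics?
\end{question}

\end{document}
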